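# The logarithmic Sobolev constant of the adjacent transposition shuffle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ cards in a row, each pair of neighbours being exchanged at rate one. We prove that for all sufficiently large $n$ the logarithmic Sobolev constant of this chain is exactly $1-\cos(\pi/n)$. This is half the spectral gap, and it is the constant of a single card. The same value follows for the symmetric exclusion process on the segment, with any number of particles and of colours.

## 1. Introduction

We consider $n$ cards on the sites $1,\dots,n$, where the cards on any two neighbouring sites are exchanged at rate one. This is the adjacent transposition shuffle, also called the interchange or stirring process on the segment. Each card performs a simple random walk. If the cards are painted in two colours and only the colours are recorded, one obtains the symmetric simple exclusion process. All these chains have the same spectral gap $\lambda=2-2\cos(\pi/n)$ (Bacher [1]). The analogous statement on a general graph is Aldous' conjecture, proved in [5].

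The logarithmic Sobolev constant $\alpha$ of a reversible chain is at most half its spectral gap, and it is known exactly in few cases. For one card $\alpha=\lambda/2$, as follows by folding from the theorem of Chen and Sheu on even cycles [7]. General odd cycles were settled only recently [11]. For independent walkers the identity would persist by tensorization, but the cards are not independent. Estimates of $\alpha$ for exclusion and interchange processes are given in [6, 16, 17]; they leave at least a multiplicative constant undetermined. Mixing times are known to leading order [15, 18] (see [8, 13] for other graphs), but they do not determine $\alpha$.

Bristiel and Caputo [3, Section 1.4] asked on which graphs Aldous' identity has an exact entropic counterpart. They showed that it fails on the complete graph and proposed the segment as a candidate. The purpose of this paper is to answer the logarithmic Sobolev form of this question on long segments: we shall prove that $\alpha=\lambda/2$ for the whole deck, with no error term, once $n$ is large enough.

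The proof differentiates the Dirichlet form along the semigroup, following Bakry and Émery [2]; see [10] for the circle and [4] for discrete chains. At quadratic order it reduces to Kassabov's computation of the gap through angles between subspaces [14]. The new part is the treatment of the higher orders. The cubic terms are cancelled by a telescoping sum, the quartic terms are controlled by a computation on four cards, and large oscillations by an inequality on three cards.

## 2. Model and results

Let $n\ge4$. A configuration is an ordering $\sigma=(\sigma_1,\dots,\sigma_n)$ of the cards, and $\mathsf E$ is the uniform average. For $1\le j\le n-1$, the *swap $j$* exchanges $\sigma_j$ and $\sigma_{j+1}$ and produces $\sigma^j$. Write $u_j(\sigma)=u(\sigma^j)$ and $\nabla_ju=u_j-u$. The generator, semigroup and Dirichlet form are
$$
L=\sum_{j=1}^{n-1}\nabla_j,\qquad P_t=e^{tL},\qquad \mathcal E(f,g)=\frac12\sum_{j=1}^{n-1}\mathsf E[\nabla_jf\,\nabla_jg].
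$$
We set $\mathcal E(u)=\mathcal E(u,u)$, $\operatorname{Ent}f=\mathsf E[f\log f]-\mathsf Ef\log\mathsf Ef$ and $\lambda=2-2\cos(\pi/n)$. The logarithmic Sobolev constant is the largest $\alpha$ such that $\alpha\operatorname{Ent}(u^2)\le\mathcal E(u)$ for all $u$.

**Theorem 2.1.** *There is $n_0$ such that for all $n\ge n_0$ and all real functions $u$,*
$$
\frac\lambda2\operatorname{Ent}(u^2)\le\mathcal E(u). \tag{2.1}
$$

**Corollary 2.2.** *Let $n\ge n_0$. Paint the cards in any way that uses at least two colours, and consider the process of the colours. With $n$ colours this is the shuffle itself.*

1. *Its logarithmic Sobolev constant equals $\lambda/2$.*
2. *$\operatorname{Ent}(P_tf)\le e^{-2\lambda t}\operatorname{Ent}f$ for all $f\ge0$, and the rate $2\lambda$ is optimal.*
3. *For $1<p\le q<\infty$, $\|P_t\|_{p\to q}\le1$ if and only if $e^{2\lambda t}\ge(q-1)/(p-1)$.*

*Proof.* Apply (2.1) to functions of the colours. For a reversible chain, a logarithmic Sobolev inequality with constant $\alpha$ implies entropy decay at rate $4\alpha$, and $\|P_t\|_{p\to q}\le1$ when $e^{4\alpha t}\ge(q-1)/(p-1)$; see [9, 12].

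For optimality, let $\phi$ be the sum of $\cos(\pi(x-\frac12)/n)$ over the sites $x$ carrying the first colour. Then $\phi\ne0$ and $L\phi=-\lambda\phi$. Expanding each inequality to second order at $1+\delta\phi$, as $\delta\to0$, shows that it cannot be improved. ∎

The number $n_0$ comes from compactness arguments and is not computed. The question in [3] is stated for an entropy constant $\kappa$ with $2\alpha\log2\le\kappa\le2\alpha$, and also for boxes in higher dimension. We do not prove the stronger identity $\kappa=\lambda$, and we do not treat boxes.

## 3. The local inequality

For $u>0$ define
$$
\Gamma_{jl}=2\,\mathsf E\Big[\frac{\nabla_ju\;\nabla_l(u^2)}{u}\Big]=2\,\mathsf E\Big[\frac{u_ju_l^2}{u}-uu_j\Big].
$$
Symmetrizing with the swap $j$ gives
$$
\Gamma_{jj}=\mathsf E\frac{(u_j^2-u^2)^2}{uu_j}=4X_j+R_j,\qquad X_j=\mathsf E(\nabla_ju)^2,\quad R_j=\mathsf E\frac{(\nabla_ju)^4}{uu_j}. \tag{3.1}
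$$
When $|j-l|\ge2$ the two swaps commute, and the same symmetrization gives
$$
\Gamma_{jl}=\mathsf E\frac{(\nabla_ju\,\nabla_lu-u\,\nabla_j\nabla_lu)^2}{uu_j}\ge0. \tag{3.2}
$$

We shall prove that, for $n$ large,
$$
\sum_{j,l}\Gamma_{jl}\ge\frac\lambda2\sum_j\Gamma_{jj}. \tag{3.3}
$$
This implies (2.1). Indeed, let $f>0$, $f_t=P_tf$ and $u=\sqrt{f_t}$. The logarithmic mean is at least the geometric mean, so $\mathcal E(f_t,\log f_t)\le\frac12\sum_j\Gamma_{jj}$ by (3.1). Therefore
$$
-\frac{d}{dt}\mathcal E(\sqrt{f_t})=\frac12\sum_{j,l}\Gamma_{jl}\ge\frac\lambda2\,\mathcal E(f_t,\log f_t)=-\frac\lambda2\frac{d}{dt}\operatorname{Ent}f_t .
$$
Integration over $t\ge0$ gives (2.1) for positive $u$. The general case follows by continuity and $\mathcal E(|u|)\le\mathcal E(u)$.

To localize (3.3), call a *hexagon at $j$*, for $1\le j\le n-2$, an orbit of the group generated by the swaps $j$ and $j+1$. It is a cycle of six configurations. On such a hexagon $h$ let $\mathsf E_h$ be the average, $\bar u=\mathsf E_hu$, $a=\nabla_ju$ and $b=\nabla_{j+1}u$. Define
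$$
\begin{aligned}
H(h)&=\mathsf E_h\Big[2a^2+2b^2+8ab+\frac{(a+b)(a^2+ab+b^2)}u\Big]\\
&=\mathsf E_h\Big[(u_j+u_{j+1})\Big(\frac{u_j^2+u_ju_{j+1}+u_{j+1}^2}u-3u\Big)\Big].
\end{aligned}\tag{3.4}
$$
Both lines equal $\frac12(\Gamma_{jj}+\Gamma_{j+1,j+1})+\Gamma_{j,j+1}+\Gamma_{j+1,j}$ computed with $\mathsf E_h$ in place of $\mathsf E$. Let $H_j$ be the average of $H(h)$ over the hexagons at $j$, and put $H_0=\Gamma_{11}$ and $H_{n-1}=\Gamma_{n-1,n-1}$. Set
$$
W_j=\tfrac12(H_{j-1}+H_j)+\Gamma_{j-1,j+1}+\Gamma_{j+1,j-1},
$$
where the last two terms are omitted for $j=1,n-1$. By (3.2), $\sum_{j,l}\Gamma_{jl}\ge\sum_{j=1}^{n-1}W_j$.

We next introduce the terms that will telescope. Let
$$
t_j=\frac{\sin((j+1)\pi/n)}{\sin(j\pi/n)}\in\Big[\frac12,2\Big],\qquad \gamma=\frac{1-\lambda}{3-\lambda},\qquad \chi(z)=\Big(1+\frac z\eta\Big)^{-\varepsilon},
$$
with $\varepsilon\in(0,\frac14]$ and $\eta\in(0,1]$ to be chosen. For a hexagon $h$ at $j$ put
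$$
J(h)=(t_j-1)\,\mathsf E_ha^2+(1-t_j^{-1})\,\mathsf E_hb^2-\gamma\,\frac{\mathsf E_h[ab(a-b)]}{\bar u},\qquad z(h)=\frac{\mathsf E_h[a^2+b^2]}{\bar u^2}. \tag{3.5}
$$
Let $J_j$ and $\hat J_j$ be the averages of $J(h)$ and of $\chi(z(h))J(h)$ over the hexagons at $j$. Both are set to zero for $j=0,n-1$. Then (3.3) follows by summation from
$$
\Delta_j:=W_j-(\hat J_j-\hat J_{j-1})-\frac\lambda2\Gamma_{jj}\ge0,\qquad 1\le j\le n-1. \tag{3.6}
$$

Call a *window at $j$* an orbit of the group generated by those of the swaps $j-1,j,j+1$ that exist. An *interior* window, $2\le j\le n-2$, has 24 configurations. An *end* window, $j=1$ or $n-1$, is a single hexagon. The quantity $\Delta_j$ is the average over windows of the same expression computed within one window, and this expression is homogeneous of degree two in $u$.

We therefore fix a window. From now on $\mathsf E$ is the average over it and $\|\cdot\|$ is the corresponding $L^2$ norm. We normalize
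$$
u=1+v,\qquad \mathsf Ev=0,\qquad r=\|v\|,
$$
and write $W,\Delta$ for $W_j,\Delta_j$. Theorem 2.1 is a consequence of the following two statements, which are proved in the next sections.

- For any $\varepsilon\in(0,\frac14]$ and $r_0>0$ there is $\eta_0>0$ such that
$$
\Delta\ge0\quad\text{if } r\ge r_0,\ \ \eta\le\eta_0,\ \ \lambda\le\eta_0. \tag{3.7}
$$
- There are $\varepsilon\in(0,\frac14]$ and $r_0,c_0\in(0,1)$ such that
$$
\Delta\ge0\quad\text{if } r\le r_0,\ \ \eta\le r_0^2,\ \ \lambda\le c_0\eta. \tag{3.8}
$$

Indeed, take $\varepsilon$ and $r_0$ from (3.8), then $\eta=\min(\eta_0,r_0^2)$, and then $n_0$ so large that $\lambda\le c_0\eta$ for $n\ge n_0$.

Below, $c$ and $C$ denote positive absolute constants, independent in particular of $n,j,\varepsilon,\eta$. The same holds for the constants implicit in $O(\cdot)$ and $\asymp$.

## 4. Proof of (3.7)

In the Appendix we prove that
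$$
H(h)\ge0,\ \text{ with equality only if } u \text{ is constant on } h. \tag{4.1}
$$
With (3.1) and (3.2), this shows that $W>0$ unless $u$ is constant on the window.

Since $u\le24$, the second line of (3.4) gives, for every swap $l$ of the window,
$$
W\ge\tfrac12\mathsf E[u_l^3/u]-C. \tag{4.2}
$$
If $W\le1$, then (4.2) gives $u\ge cu_l^3$ everywhere. The window is connected and $\max u\ge1$, so $\min u\ge c$. Thus the set of positive $u$ with $\mathsf Eu=1$, $W\le1$ and $r\ge r_0$ is compact. Consequently $W\ge w(r_0)>0$ whenever $r\ge r_0$. The number $w(r_0)$ does not depend on $n$ or $j$, because the functional $W$ does not involve $t_j$ or $\lambda$.

By (4.2) we also have $\Gamma_{jj}\le4W+C$. Finally, $|J(h)|\le Cz(h)$ and $z(h)\le C$, while $z\chi(z)\le\eta^\varepsilon z^{1-\varepsilon}$. Hence, for $\lambda\le\frac12$,
$$
\Delta\ge(1-2\lambda)\,w(r_0)-C\lambda-C\eta^\varepsilon ,
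$$
which proves (3.7). ∎

## 5. Proof of (3.8)

The case $r=0$ is trivial. In this section and the next, $r$ is positive and smaller than a suitable absolute constant. We compare $\Delta$ with the functional without cutoff,
$$
\widetilde W=W-(J_j-J_{j-1})-2\lambda X_j .
$$

In an interior window, relabel the sites $1,2,3,4$ and the swaps $1,2,3$. For each of the four cards $e$ there is a hexagon $h_e^-$ on which $e$ stays at site 4, and a hexagon $h_e^+$ on which $e$ stays at site 1. We write $J_-,J_+$ for $J_{j-1},J_j$, and likewise $\hat J_\pm$.

Put $s_-=1/t_{j-1}$ and $s_+=t_j$, so that $s_-+s_+=2-\lambda$. We regard $s=(s_-,s_+)$ as a free parameter in the compact set $\{s_\pm\ge\frac12,\ s_-+s_+\le2\}$. It determines $\lambda$ and $\gamma$. Let $\rho=\max|s_\pm-1|$.

For a function $\theta$ on the four cards with zero sum, write $\theta_x=\theta(\sigma_x)$. Let $V_s$ be the three-dimensional space of functions
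$$
g=-s_-\theta_1+\theta_3+(1+s_+)\theta_4 .
$$
These are the functions of mean zero such that
$$
\nabla_1g=s_-(\theta_1-\theta_2),\qquad\nabla_2g=\theta_2-\theta_3,\qquad\nabla_3g=s_+(\theta_3-\theta_4). \tag{5.1}
$$
From now on $g$, with its $\theta$, is the orthogonal projection of $v$ on $V_s$, and $d=\|v-g\|$. Let $g_0$ and $d_0$ be the same objects for $s=(1,1)$.

The three gradients of $g_0$ have equal norms, while those of $g$ are in the ratio $s_-:1:s_+$. So $\rho\|\nabla_2g\|\le C\|g-g_0\|$. Since $r\le C\|\nabla_2g\|+d$, we get
$$
\rho r\le C(d+d_0). \tag{5.2}
$$

We postpone the proof of the following bounds.

- In an interior window,
$$
W\ge c(d_0^2+r^4),\qquad \widetilde W\ge c(d^2+r^4)-C\rho^2r^4. \tag{5.3}
$$
- In an end window,
$$
W\ge cr^2,\qquad\widetilde W\ge-Cr^4. \tag{5.4}
$$
- In an interior window there is $z_*\asymp r^2$ such that, with $\chi_*=\chi(z_*)$,
$$
\mathrm{Err}:=\hat J_+-\hat J_--\chi_*(J_+-J_-)\le C\sqrt\varepsilon\,\chi_*\big[d^2+r^4+(1-\chi_*)\rho^2r^2\big]. \tag{5.5}
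$$

**Claim.** *The bounds (5.3)–(5.5) imply (3.8).*

*Proof.* In an end window take $z_*=z(h)\asymp r^2$ and $\mathrm{Err}=0$. In both cases (3.1) gives
$$
\Delta=\chi_*\widetilde W+(1-\chi_*)W-\mathrm{Err}-2\lambda(1-\chi_*)X_j-\tfrac\lambda2R_j . \tag{5.6}
$$
From the definition of $\chi$,
$$
c\,\varepsilon\min(1,r^2/\eta)\le1-\chi_*\le Cr^2/\eta. \tag{5.7}
$$
So the last two terms of (5.6) are $O(\lambda r^4/\eta)$. Moreover, when $r\le r_0$ and $\eta\le r_0^2$,
$$
1-\chi_*\ge c\,\varepsilon r^2/r_0^2. \tag{5.8}
$$

In an end window, (5.4) and (5.8) give $\Delta\ge(c\varepsilon r_0^{-2}-C-C\lambda/\eta)\,r^4$.

In an interior window, (5.2) gives $\chi_*d^2+(1-\chi_*)d_0^2\ge c\chi_*(1-\chi_*)\rho^2r^2$. Hence, by (5.3) and (5.5),
$$
\Delta\ge(c-C\sqrt\varepsilon)\big[\chi_*d^2+r^4+\chi_*(1-\chi_*)\rho^2r^2\big]-C\chi_*\rho^2r^4-C\lambda r^4/\eta .
$$
First fix $\varepsilon$ so that $c-C\sqrt\varepsilon\ge c/2$. Then take $r_0$ so small that, by (5.8), the term $C\chi_*\rho^2r^4$ is absorbed and $c\varepsilon r_0^{-2}-C\ge1$ in the end windows. Finally take $c_0$ small. ∎

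**Proof of (5.5).** For a card $e$ let $\theta^e=(\theta(p)+\theta(e)/3)_{p\ne e}$. This is the restriction of $\theta$ to the other three cards, centred to have zero sum. Let $w_e=|\theta^e|^2$ and $w=\sum_ew_e$, so that $w\asymp\|g\|^2$.

If $\|g\|<r/2$, take $z_*=r^2$. Otherwise define $z_*$ by
$$
\chi(z_*)=\frac1w\sum_ew_e\,\chi(2w_e). \tag{5.9}
$$
Since $\chi$ is decreasing, $z_*\le2w$. Since $x\mapsto\chi(1/x)$ is concave and increasing, Jensen's inequality gives $z_*\ge w/2$. So $z_*\asymp r^2$ in both cases.

Set $\omega=\sqrt\varepsilon\,\chi_*\sqrt{1-\chi_*}$. We first show that
$$
\sqrt z\,\big(|\chi(z)-\chi_*|+z|\chi'(z)|\big)\le C\omega r,\qquad 0\le z\le Cr^2. \tag{5.10}
$$
Let $\tau=(\eta+z_*)/(\eta+z)\ge c$. Then
$$
|\chi(z)-\chi_*|\le\varepsilon\chi_*|\log\tau|\max(1,\tau^\varepsilon),\qquad z|\chi'(z)|=\varepsilon\chi_*\tau^\varepsilon\frac z{\eta+z}.
$$
If $z_*\le\eta$, then $\tau\le2$ and both quantities are at most $C\varepsilon\chi_*z_*/\eta$. If $z_*>\eta$, then $\tau\le2z_*/z$ and both are at most $C\varepsilon\chi_*\max(1,\sqrt\tau)$, because $\varepsilon\le\frac14$. So the left side of (5.10) is at most $C\varepsilon\chi_*r\min(1,r^2/\eta)$, and (5.10) follows from (5.7).

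Now put $\Psi(h)=(\chi(z(h))-\chi_*)J(h)$, so that
$$
\mathrm{Err}=\frac14\sum_e\big[\Psi(h_e^+)-\Psi(h_e^-)\big].
$$
Regard $\Psi$ as a function of $\bar u$ and of $y=u-\bar u$ on the hexagon. On the region $\|y\|\le Cr$, $|\bar u-1|\le Cr$, formula (3.5) gives
$$
|J|\le C(\rho+r)\|y\|^2,\qquad |\partial_yJ|\le C(\rho+r)\|y\|,\qquad |\partial_{\bar u}J|\le C\|y\|^3 .
$$
By (5.10), $|\partial_y\Psi|\le C\omega(\rho+r)r$ and $|\partial_{\bar u}\Psi|\le C\omega(\rho+r)r^2$. We may thus replace $(y,\bar u)$ by $(g-\mathsf E_hg,\,1)$ on every hexagon, with an error at most
$$
C\omega\,(\rho r+r^2)(d+r^2). \tag{5.11}
$$

After this replacement, consider first the contribution of the cubic term of $J$. Identify both $h_e^+$ and $h_e^-$ with the orderings of the three cards other than $e$. By (5.1), the two functions $g-\mathsf E_hg$ differ by $O(\rho r)$. The cubic term is the same functional on both hexagons. By (5.10) its contribution is $O(\omega r^2\cdot\rho r)$, which is bounded by (5.11).

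For the quadratic terms, (5.1) shows that $(\mathsf E_ha^2,\mathsf E_hb^2)$ equals $(s_-^2w_e,w_e)$ on $h_e^-$ and $(w_e,s_+^2w_e)$ on $h_e^+$. Their contribution is therefore
$$
\frac14\sum_\pm\sum_ew_e\,(s_\pm^2-1)\big[\chi((1+s_\pm^2)w_e)-\chi_*\big]. \tag{5.12}
$$
If $\|g\|\ge r/2$, then by (5.9) we may replace $\chi_*$ by $\chi(2w_e)$ in (5.12). Every term is then nonpositive, since $\chi$ is decreasing. If $\|g\|<r/2$, then $d\ge r/2$, and by (5.10) the sum is $O(\omega\rho r^2)=O(\omega\rho rd)$.

Thus $\mathrm{Err}$ is bounded above by (5.11). The definition of $\omega$ and the inequality $2xy\le x^2+y^2$ give (5.5). ∎

## 6. Proof of (5.3) and (5.4)

We begin with coordinates on a hexagon. A function of an ordering $(p,q,k)$ of three cards is the sum of a constant, a multiple of the sign of the ordering, and a function $\phi_1(p)+\phi_2(q)+\phi_3(k)$. Hence
$$
a=A_p-A_q+\zeta\,\mathrm{sgn},\qquad b=B_q-B_k+\zeta\,\mathrm{sgn}, \tag{6.1}
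$$
where $\zeta\in\mathbb R$ and $A,B$ are vectors indexed by the three cards, with zero sum. Write $\langle\cdot\rangle$ for the sum over the three cards. Then
$$
\mathsf E_ha^2=|A|^2+\zeta^2,\qquad \mathsf E_hb^2=|B|^2+\zeta^2,\qquad \mathsf E_h[ab]=-\tfrac12\langle AB\rangle+\zeta^2 .
$$
It follows that, for $t>0$,
$$
K_t(h):=\mathsf E_h\big[2ta^2+2t^{-1}b^2+8ab\big]=2t^{-1}|tA-B|^2+(2t+2t^{-1}+8)\zeta^2. \tag{6.2}
$$

When $\zeta=0$, the identity $(A_p-A_q)^2=2|A|^2-3A_k^2$ and its analogue for $B$ give
$$
\mathsf E_h[a^2b]=\tfrac32\langle A^2B\rangle,\qquad\mathsf E_h[ab^2]=-\tfrac32\langle AB^2\rangle. \tag{6.3}
$$
In general (6.3) holds with an error $O(r\zeta^2+r|\zeta||A-B|)$. Indeed, the terms linear in $\zeta$ vanish when $A=B$, because a nonzero antisymmetric polynomial in three variables has degree at least three.

We now expand $\widetilde W$ in powers of $v$ in an interior window.

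**Quadratic terms.** Let $K_-$ be the average of $K_{1/s_-}(h_e^-)$ over $e$, let $K_+$ be that of $K_{s_+}(h_e^+)$, and set
$$
K=\tfrac12(K_-+K_+),\qquad \xi=\nabla_1\nabla_3v .
$$
By (3.2) and (3.4), the quadratic part of $W$ is
$$
K+2\,\mathsf E\xi^2+(1-s_-^{-1})X_1+\lambda X_2+(1-s_+^{-1})X_3 .
$$
The last three terms form the quadratic part of $J_+-J_-+2\lambda X_2$. So the quadratic part of $\widetilde W$ is
$$
Q_s(v)=K+2\,\mathsf E\xi^2\ge0 .
$$

The kernel of $Q_s$ on functions of mean zero is $V_s$. It contains $V_s$ by (5.1) and (6.2). Conversely, suppose $Q_s(v)=0$. Since $\xi=0$, $\nabla_1v$ is an antisymmetric function of $(\sigma_1,\sigma_2)$ alone. Since $\zeta=0$ on each $h_e^-$, its sum around every triangle of cards vanishes. So it has the form $s_-(\theta_1-\theta_2)$. The relations $B=tA$ from (6.2) then give the other two identities in (5.1).

By compactness in $s$, we conclude that $Q_s(v)\ge cd^2$.

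**Cubic terms.** We show that the cubic part of $\widetilde W$ vanishes on $V_s$. On $V_s$ we have $\xi=0$, so the terms (3.2) are of fourth order. Since $\mathsf E_ha^3=\mathsf E_hb^3=0$, the cubic part of $\frac12H$ is the average of $ab(a+b)$. Let
$$
\mu=\mathsf E[(\theta_1-\theta_2)^2(\theta_2-\theta_3)]=-\mathsf E[(\theta_1-\theta_2)(\theta_2-\theta_3)^2].
$$
By (5.1), the cubic part of $\widetilde W$ at $g$ is $\mu$ times
$$
s_-(s_--1)+s_+(1-s_+)+\gamma\big[s_+(1+s_+)-s_-(1+s_-)\big]=(s_+-s_-)\big[\gamma(3-\lambda)-(1-\lambda)\big]. \tag{6.4}
$$
This is zero by the choice of $\gamma$.

Let $\mathcal R$ denote any term which is $O(r(d^2+r^4))$. Taylor's formula now gives
$$
\widetilde W=G_s+\mathcal R,\qquad G_s=Q_s(v-g)+T_s(g,g,v-g)+U_s(g). \tag{6.5}
$$
Here $T_s$ is trilinear, $U_s$ is a quartic form, and both are continuous in $s$. In particular
$$
G_s\ge cd^2-Cr^4. \tag{6.6}
$$

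**Quartic terms at $s=(1,1)$.** Here $\lambda=0$, $\gamma=\frac13$ and $d=d_0$. On $h_e^\pm$ we have
$$
A=\theta^e+O(d),\qquad B=\theta^e+O(d),\qquad\zeta=O(d),\qquad\bar u=1\mp2\theta(e)+O(d).
$$
For $v=g$ one has $u-\bar u=-(a+b)$, $a^2+ab+b^2=\frac32w_e$ and $\mathsf E_h(a+b)^2=w_e$. Insert $1/u=1/\bar u-(u-\bar u)+O(r^2)$ in (3.4) and use (6.3). This gives
$$
H(h_e^\pm)=K_1(h_e^\pm)+\frac{\langle A^3\rangle-\langle B^3\rangle}{\bar u}+\frac32w_e^2+\mathcal R,\qquad J(h_e^\pm)=-\frac{\langle A^3\rangle+\langle B^3\rangle}{2\bar u}+\mathcal R. \tag{6.7}
$$

Define
$$
Z=(\theta_1-\theta_2)(\theta_3-\theta_4),\qquad S=\mathsf EZ^2,\qquad D=2\,\mathsf E(\xi-Z)^2,\qquad N=\frac14\sum_e\frac32w_e^2=\mathsf E(\theta_1-\theta_2)^4 .
$$
By Cauchy–Schwarz, $S\le N$. By (3.2), $\Gamma_{13}+\Gamma_{31}=D+\mathcal R$. Also $N\asymp\|g\|^4$ and $Q_s(v)\le K+2D+4S$, so
$$
K+D+N\ge c(d^2+r^4). \tag{6.8}
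$$

We can now prove the first bound in (5.3). Up to $\mathcal R$, the second term of $H$ in (6.7) equals $3\langle(\theta^e)^2(A-B)\rangle$. We have $\langle(\theta^e)^4\rangle=w_e^2/2$ and $|A-B|^2\le K_1(h)/2$. So the average of this term over the eight hexagons is at most $\sqrt{3NK/2}$ in absolute value, and
$$
W\ge K+D+N-\sqrt{3NK/2}+\mathcal R .
$$
By (6.8), $W\ge c(d_0^2+r^4)$ for small $r$. Since $W$ does not depend on $s$, this is the first bound in (5.3).

For $\widetilde W$, let $A^e$ be the vector $A$ of $h_e^+$ and $B^e$ the vector $B$ of $h_e^-$. Both describe the middle swap. By (6.7),
$$
\widetilde W=K+D+N+\frac14\sum_e\Big[\frac{\langle(A^e)^3\rangle}{\bar u(h_e^+)}-\frac{\langle(B^e)^3\rangle}{\bar u(h_e^-)}\Big]+\mathcal R .
$$
Hence $G_{(1,1)}=K+D+N+I_1+I_2$, where
$$
I_1=\sum_e\theta(e)\langle(\theta^e)^3\rangle,\qquad I_2=\frac34\sum_e\langle(\theta^e)^2(A^e-B^e)\rangle .
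$$

We claim that
$$
I_1=S-N/3. \tag{6.9}
$$
Symmetric quartic forms in four variables with zero sum are spanned by $(\sum\theta^2)^2$ and $\sum\theta^4$, so two evaluations suffice. The triple $(I_1,S,N)$ equals $(-\frac49,\frac23,\frac{10}3)$ at $\theta=(1,-1,0,0)$, and $(\frac{64}9,\frac{32}3,\frac{32}3)$ at $\theta=(1,1,-1,-1)$. This proves (6.9).

To compute $I_2$, note that by (6.1)
$$
A^e_p=\frac13\sum_{q\ne p,e}\nabla_2v(e,p,q,k),\qquad B^e_p=\frac13\sum_{q\ne p,e}\nabla_2v(k,p,q,e),
$$
where $k$ is the remaining card. Since $\nabla_2v$ is odd under the swap 2,
$$
I_2=6\,\mathsf E\Big[\nabla_2v\,\big\{(\theta_2+\tfrac13\theta_1)^2-(\theta_2+\tfrac13\theta_4)^2\big\}\Big]=2\,\mathsf E[Y\,\nabla_2v],\qquad Y=(\theta_1-\theta_4)(\theta_2-\theta_3).
$$
Now $Y(k,p,q,e)=Z(p,q,k,e)$, and by (6.1) on $h_e^-$,
$$
\nabla_2v(k,p,q,e)-\nabla_1v(p,q,k,e)=(B-A)_p-(B-A)_q .
$$
By (6.2), the mean square of the right side is at most $K_-/2$. Moreover $2\,\mathsf E[Z\nabla_1v]=-\mathsf E[Z\xi]$, because $Z$ is odd under the swap 3. Thus
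$$
|I_2+\mathsf E[Z\xi]|\le\sqrt{2SK_-}.
$$
Reversing the order of the four sites leaves $Y$ and $Z$ unchanged and gives the same bound with $K_+$. So the bound holds with $K$ in place of $K_-$.

Finally $|\mathsf E[Z\xi]-S|\le\sqrt{SD/2}$. Using (6.9), $S\le N$ and Cauchy–Schwarz, we obtain
$$
G_{(1,1)}\ge K+D+\tfrac23N-\sqrt{2SK}-\sqrt{SD/2}\ \ge\ (K+D)+\tfrac23N-\sqrt{\tfrac52N(K+D)} .
$$
Since $\frac52<4\cdot\frac23$, the right side is a positive definite form in $(\sqrt{K+D},\sqrt N)$. By (6.8), $G_{(1,1)}\ge c(d^2+\|g\|^4)$.

**Conclusion of the proof of (5.3).** The function $G_s$ is continuous in $s$. It is homogeneous of degree four under $(g,v-g)\mapsto(\delta g,\delta^2(v-g))$. By compactness of the set $d^2+\|g\|^4=1$, there is $\rho_0>0$ such that $G_s\ge c(d^2+\|g\|^4)$ for $\rho\le\rho_0$. For $\rho>\rho_0$ we use (6.6). In both cases $G_s\ge c(d^2+r^4)-C\rho^2r^4$. For small $r$ the remainder in (6.5) is absorbed, and the second bound in (5.3) follows. ∎

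**Proof of (5.4).** Reversing the order of the sites exchanges $a$ and $b$, sends $t_j$ to $t_{n-1-j}=1/t_j$, and changes the sign of $J$. So it suffices to treat $j=1$, where $t_1=2-\lambda$.

The quadratic part of $W$ is $2\,\mathsf Ea^2+\frac12K_1(h)$. By (6.2) it is positive definite on functions of mean zero, which gives the first bound.

The quadratic part of $\widetilde W$ is $\frac12K_{t_1}(h)$. By (6.2) it is at least $c$ times the squared distance from the subspace $\{\zeta=0,\ B=t_1A\}$. By (3.1), $\Gamma_{11}$ has no cubic term. On that subspace the cubic part of $\widetilde W$ is therefore a multiple of (6.4) with $s_-=0$ and $s_+=t_1$, and it vanishes. As in (6.5)–(6.6), this gives $\widetilde W\ge-Cr^4$. ∎

## Appendix

We prove (4.1). Let $x_1,x_2,x_3$ be the values of $u$ at three alternate vertices of the hexagon, and let $y_i$ be the value opposite to $x_i$. The neighbours of $y_i$ are $x_k$ and $x_l$, where $\{i,k,l\}=\{1,2,3\}$. Put $m_i=x_k+x_l$, $F_i=m_i(x_k^2+x_kx_l+x_l^2)$ and
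$$
\Phi(x,y)=\sum_i\Big(\frac{F_i}{y_i}-3m_iy_i\Big)+2\Big(\sum_iy_i\Big)^2-2\Big(\sum_ix_i\Big)^2 .
$$
By the second line of (3.4), $6H(h)=\Phi(x,y)+\Phi(y,x)$. If $x$ and $y$ are both constant, this equals $18(x_1^2-y_1^2)^2/(x_1y_1)$. So (4.1) follows from the next statement.

**Proposition A.1.** *For positive $x,y$ we have $\Phi(x,y)\ge0$, with strict inequality unless $x_1=x_2=x_3$.*

*Proof.* By homogeneity assume $\sum x_i=1$. Let
$$
\beta_i=\frac{1-3x_i}2\in\Big(-1,\frac12\Big),\qquad\delta=\frac23\sum_i\beta_i^2=1-3(x_1x_2+x_2x_3+x_3x_1).
$$
Then $\sum\beta_i=0$, which implies $\beta_i^2\le\delta\le1$. Also
$$
m_i=\tfrac23(1+\beta_i),\qquad F_i=\tfrac29(1+\beta_i)(1+\delta+2\beta_i).
$$

Use $2\Sigma^2\ge(4+2\delta)\Sigma-\frac12(2+\delta)^2$ with $\Sigma=\sum y_i$. The coefficient of $y_i$ becomes $2(1+\delta-\beta_i)>0$. Minimizing over each $y_i$ gives
$$
\Phi\ge\frac43\sum_i\sqrt{\Pi(\beta_i)}-4-2\delta-\frac{\delta^2}2=\frac43\sum_i\Big[\sqrt{\Pi(\beta_i)}-\ell(\beta_i)\Big],
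$$
where
$$
\Pi(\beta)=(1+\beta)(1+\delta+2\beta)(1+\delta-\beta),\qquad\ell(\beta)=1+\delta+\Big(1+\frac\delta2\Big)\beta-\Big(1-\frac\delta4\Big)\beta^2 .
$$
We have $\Pi(\beta_i)>0$, and a term with $\beta_i=0$ vanishes. It remains to show that $\sqrt{\Pi(\beta)}>\ell(\beta)$ for $\beta=\beta_i\ne0$. We may assume $\ell(\beta)>0$. Expanding,
$$
\Pi-\ell^2=\beta^2M,\qquad M=\frac14\delta(2-\delta)(3+\beta)-\Big(1-\frac\delta4\Big)^2\beta^2 ,
$$
so we need $M>0$.

Suppose $\beta\ge-\frac78$. Since $M$ is increasing in $\delta\in[0,1]$ and $\delta\ge\beta^2$,
$$
M\ge\frac{\beta^2}{16}\big[4(1+\beta)(2-\beta^2)-\beta^4\big]\ge\frac{\beta^2}{16}\Big[\frac{79}{128}-\Big(\frac78\Big)^4\Big]>0 .
$$

Suppose $\beta<-\frac78$, so that $\delta>\frac34$. From $\ell(\beta)>0$,
$$
M>\frac14\delta(2-\delta)(3+\beta)-\Big(1-\frac\delta4\Big)\Big[1+\delta+\Big(1+\frac\delta2\Big)\beta\Big].
$$
The right side is decreasing in $\beta$, and at $\beta=-\frac78$ it equals $(34\delta-25\delta^2-8)/64$. This concave function of $\delta$ is positive at $\delta=\frac34$ and at $\delta=1$. Hence $M>0$. ∎
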